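\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem*{Main}{Main Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title{From cuts to an $\R$-tree with no small splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{20E08, 20F65}

\begin{abstract}
We construct a finitely presented group which acts on an $\R$-tree with finite
arc stabilizers and no fixed point, but does not split over any small subgroup.
This answers the finitely presented case of a question of Morgan and Shalen,
and shows that stability cannot be dropped from the splitting theorem of
Bestvina and Feighn.
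\end{abstract}
\maketitle

\section{Introduction}

An action on an $\R$-tree is usually built in order to obtain a splitting.
Call a group \emph{small} if it has no free subgroup of rank two. Morgan and
Shalen \cite{MS} obtained splittings of $3$-manifold groups from actions with
small arc stabilizers, and their work led to the following question (see
\cite{SH1,SH2}).

\begin{quote}
If a group acts isometrically on an $\R$-tree, with small arc stabilizers and
no global fixed point, must it split over a small subgroup?
\end{quote}

Rips dealt with free actions of finitely generated groups (see \cite{GLP}).
Bestvina and Feighn \cite{BF} showed that the answer is yes if the group is
finitely presented and the action is \emph{stable}: every arc contains an arc
all of whose subarcs have the same stabilizer. Sela \cite{SEL} and Guirardel
\cite{GUI} treated finitely generated groups under further conditions on arc
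stabilizers, and Fioravanti \cite{FIO} has recently studied actions under an
accessibility hypothesis.

For finitely generated groups the answer is no. Dunwoody \cite{D2} found
unstable actions with finite arc stabilizers, and Minasyan \cite{MIN} found a
fixed point free action with finite arc stabilizers of a group which does not
split at all. A finitely presented group with a fixed point free action on an
$\R$-tree always splits over some subgroup \cite{LP}. As far as we know, it has
remained open whether that subgroup can be taken to be small when the arc
stabilizers are small. We show that it cannot.

Our construction resembles Swenson's passage from cuts to trees \cite{SWE}, which
continues work of Bowditch \cite{BOW}. There the cuts are allowed to be
infinite and need not contain minimal cuts. Provided that they do not cross,
and that their pairwise intersections do not separate, they fit into a tree
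together with the \emph{blobs}, the maximal sets which no cut separates. Our tree
can also be described by cuts and blobs. Since the cuts do not see inside a blob, a blob
and its stabilizer can be enlarged without changing any arc stabilizer. We
first build an infinitely presented group, with a family of cuts, in such a way
that all but finitely many of the relations follow from relations holding in
the stabilizer of one blob. We then enlarge that stabilizer to a finitely
presented group.

A subgroup $E$ of a finitely generated group $G$ has \emph{codimension one} if
there is an infinite set $\bar A\subseteq E\backslash G$, with infinite
complement, such that $\bar A\triangle\bar Ag$ is finite for every $g\in G$. If
a finite index subgroup of $G$ splits over $E$, as a proper amalgam or an HNN
extension, then $E$ has codimension one in $G$ \cite{SCO}.

\begin{Main}
There is a finitely presented group $G$ with an isometric action on an
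$\R$-tree $T$ such that:
\begin{enumerate}[(I)]
\item the action is minimal and has no global fixed point;
\item every arc stabilizer is finite;
\item every subgroup of codimension one in $G$ contains a free group of rank
two.
\end{enumerate}
In particular, no finite index subgroup of $G$ splits over a small subgroup.
\end{Main}

By \cite{BF}, every stable action of $G$ with small arc stabilizers has a
global fixed point. The group $G$ contains an infinite locally finite subgroup,
and we do not decide the question for torsion-free groups.

Several ingredients come from elsewhere. Limits of folding sequences with
growing finite groups were used by Dunwoody \cite{D2} and Minasyan \cite{MIN},
whose examples are the closest to ours. Our cuts carry a transverse measure, so
we need only the metric form of the passage from cuts to trees
(Lemma~\ref{L:tree}), which is classical. Lemma~\ref{L:hyp} is a standard train
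track argument \cite{BH}, and the marked edges in Theorem~\ref{T:codim} are a
form of Dunwoody's tracks \cite{D1}. The new point is Theorem~\ref{T:fp}, where
a generation property of the finite groups lets finitely many relations
propagate through the whole folding sequence. It is similar in spirit to the
amalgam argument in Higman's embedding theorem \cite{HIG}.

\section{Finite groups to $\R$-trees}

We write $h^g=g^{-1}hg$. Arcs are nondegenerate, and the stabilizer of an arc
is its pointwise stabilizer. We use ping-pong in the following form. If the
axes of two hyperbolic isometries of an $\R$-tree have bounded intersection,
then suitable powers of them freely generate a free group. If the axes meet in
a single point, there is no need to take powers.

\subsection{Some linear algebra}

Over a given field, let $M_n$ be the algebra of $n\times n$ matrices, and put
\[
A=M_3\otimes1\otimes1\ \subseteq\ B=M_3\otimes M_3\otimes1\ \subseteq\
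M=M_3\otimes M_3\otimes M_3 .
\]

\begin{Lem}\label{L:u}
Over some finite field $\F$ of characteristic $3$ there is an invertible
$u\in M$ such that $A$ and $uAu^{-1}$ generate $M$, and $B\cap uBu^{-1}=\F$.
\end{Lem}

\begin{proof}
Work first over the algebraic closure of $\F_3$. The set of $u\in\GL_{27}$ for
which $A$ and $uAu^{-1}$ generate $M$ is Zariski open. To see that it is
nonempty, write $M=M_3\otimes M_9$ and take the block diagonal matrix
$u=\operatorname{diag}(1,y,z)$, where $y$ is diagonal with distinct nonzero
entries and $z$ is a cyclic permutation matrix. Then $y$ and $z$ generate
$M_9$, and $uAu^{-1}$ contains $e_{21}\otimes y$ and $e_{31}\otimes z$.

The same holds with $Z=1\otimes1\otimes M_3$ in place of $A$. Since $\GL_{27}$
is irreducible, some $u$ works for both $A$ and $Z$. An element of
$B\cap uBu^{-1}$ commutes with $Z$ and $uZu^{-1}$, so it is a scalar. The
entries of $u$ lie in a finite field $\F$. Both conclusions are statements
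about dimension, so they hold over $\F$.
\end{proof}

\begin{Thm}\label{T:finite}
There is a computable sequence of finite nonabelian simple groups
$H_0<H_1<\cdots$, with $|H_k|\ge3^{9^k}$, and injective homomorphisms
$r_k:H_k\to H_{k+1}$, such that $r_0$ and $r_1$ are the inclusions and, for all
$k\ge0$:
\begin{enumerate}[\upshape(a)]
\item $r_{k+2}r_{k+1}(h)=r_k(h)$ for $h\in H_k$;
\item $H_{k+2}\cap r_{k+2}(H_{k+2})=r_k(H_k)$;
\item $H_{k+3}$ is generated by $H_{k+1}$ and $r_{k+2}r_{k+1}(H_{k+1})$.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $R_k=M_3(\F)^{\otimes k}$, included in $R_{k+1}$ by $x\mapsto x\otimes1$.
We first find unital algebra embeddings $\rho_k:R_k\to R_{k+1}$ with the
properties corresponding to (a), (b) and (c). Let $\rho_0$ and $\rho_1$ be the
inclusions, and suppose that $\rho_k$ and $\rho_{k+1}$ are given.

If one matrix algebra is unitally embedded in another, then its centralizer is
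a matrix algebra, and the larger algebra is the tensor product of the two.
Apply this to the chains
\[
\rho_k(R_k)\subseteq R_{k+1}\subseteq R_{k+2}\subseteq R_{k+3},\qquad
\rho_{k+1}(R_k)\subseteq\rho_{k+1}(R_{k+1})\subseteq R_{k+2}.
\]
We obtain isomorphisms $\alpha:R_k\otimes M\to R_{k+3}$ and
$\beta:R_k\otimes B\to R_{k+2}$ with
\begin{gather*}
\alpha(x\otimes1)=\rho_k(x),\qquad\alpha(R_k\otimes A)=R_{k+1},\qquad
\alpha(R_k\otimes B)=R_{k+2},\\
\beta(x\otimes1)=\rho_{k+1}(x),\qquad\beta(R_k\otimes A)=\rho_{k+1}(R_{k+1}).
\end{gather*}
Define $\rho_{k+2}(\beta(x\otimes b))=\alpha(x\otimes ubu^{-1})$. Property (a)
is immediate, while (b) and (c) follow from Lemma~\ref{L:u}. A suitable
$\rho_{k+2}$ can be found by a finite search, so the sequence can be chosen to
be computable.

Let $H_k=\SL_{3^{k+1}}(\F)$, regarded as a group of $3\times3$ matrices over
$R_k$, and let $r_k$ apply $\rho_k$ to each entry. The inclusions and the maps
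$r_k$ cube determinants, and cubing is injective on $\F$. So the maps are well
defined, and (a) and (b) pass from the algebras to the groups.

The group $H_k$ is generated by the elementary matrices $E_{ij}(x)$ with
$x\in R_k$ and $1\le i\ne j\le3$. For distinct $i,j,l$, the commutator of
$E_{ij}(x)$ and $E_{jl}(y)$ is $E_{il}(xy)$. Thus the set of $x$ for which a
given subgroup contains all six matrices $E_{ij}(x)$ is closed under sums and
products. This gives (c).

Finally, $H_k$ has trivial center and hence is simple. Its upper unitriangular
subgroup already has order at least $3^{9^k}$.
\end{proof}

\subsection{A limit of virtually free groups}

Let $F$ be the free group on $s_0,s_1$, and put $s_{k+2}=s_{k+1}^{-1}s_k$. Each
pair $s_k,s_{k+1}$ is a basis of $F$. Set
\[
c_k=s_{k+1}^{-1}s_k^{-1}s_{k+1}s_k,\qquad c=c_0 .
\]
Substitution gives $c_k=s_{k+1}^{-1}s_{k+2}^{-1}s_{k+1}s_{k+2}=c_{k+1}^{-1}$.
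Hence
\begin{equation}\label{E:s}
c_k=c^{(-1)^k},\qquad s_k=s_{k+1}s_{k+2}=s_{k+2}s_{k+1}c_k .
\end{equation}

Let $\Gamma_k$ be the following HNN extension with two stable letters:
\[
\Gamma_k=\langle H_{k+2},s_k,s_{k+1}\mid
h^{s_j}=r_j(h)\text{ for }h\in H_j,\ j=k,k+1\rangle .
\]
It contains $F$. In $\Gamma_{k+1}$ we have
\begin{equation}\label{E:gen}
h^{s_k}=r_{k+2}r_{k+1}(h)\ \text{ for }h\in H_{k+1},\qquad
H_{k+3}=\langle H_{k+1},H_{k+1}^{s_k}\rangle,
\end{equation}
the second equality being (c). By (a) and \eqref{E:gen}, the identity of $F$
and the inclusion $H_{k+2}\le H_{k+3}$ define a surjection
$\Gamma_k\to\Gamma_{k+1}$.

\begin{Def}
Put $L=\bigcup H_k$, and let $K$ be the direct limit of the groups $\Gamma_k$:
\[
K=\langle L,F\mid h^{s_k}=r_k(h)\text{ for }h\in H_k,\ k\ge0\rangle .
\]
Let $P\le K$ be generated by $c$, by $L$, and by the groups $H_{k+2}^{s_k}$ for
$k\ge0$.
\end{Def}

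Both $L$ and $F$ embed in $K$. The group $K$ is a quotient of $\Gamma_0$, so it
is finitely generated, and it is recursively presented by
Theorem~\ref{T:finite}.

Let $\lambda=(\sqrt5-1)/2$, so that $1=\lambda+\lambda^2$ and
$\sum_{j\ge n}\lambda^j=\lambda^{n-2}$. There is a homomorphism $\chi:K\to\R$
with $\chi(L)=0$ and $\chi(s_k)=\lambda^k$.

Let $S_k$ be the Bass--Serre tree of $\Gamma_k$, with base vertex $v_k$. Its
edges are the translates of $[v_k,s_jv_k]$ for $j=k,k+1$. This edge has
stabilizer $H_j$, and we give it length $\lambda^j$. The Cayley tree of $F$ for
the basis $s_k,s_{k+1}$ is a subtree of $S_k$. Define the \emph{height} of
$gv_k$ to be $\chi(g)$, and extend isometrically over each edge.

There is an equivariant map $S_k\to S_{k+1}$ which sends $v_k$ to $v_{k+1}$ and
preserves heights. It sends the edge labelled $s_{k+1}$ to the edge with the
same label, and the edge labelled $s_k$ to the path labelled $s_{k+1}s_{k+2}$.
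These maps do not increase distances. We may therefore define a left invariant
pseudometric on $K$ by
\[
d_K(g,h)=\lim_{k\to\infty}d_{S_k}(gv_k,hv_k),
\]
using any lifts of $g$ and $h$ to $\Gamma_0$. Note that
$d_K(1,g)\ge|\chi(g)|$, and that $d_K(1,s_m^n)=n\lambda^m$ for $n\ge1$.

\begin{Lem}\label{L:free}
For every $n\ne0$, the subgroup $\langle c^n,H_2\rangle$ of $K$ is not small.
\end{Lem}

\begin{proof}
Choose $h\in H_2\setminus H_1$. Then $h\notin r_j(H_j)$ for $j=0,1$, and hence
for all $j$, by (b) and induction.

The axis of $c$ in $S_k$ passes through $v_k$ along the two edges
$[s_j^{-1}v_k,v_k]$, $j=k,k+1$. These lie in different orbits and have
stabilizers $r_j(H_j)$. The element $h$ fixes $v_k$ and moves both edges, so
the axes of $c$ and $hch^{-1}$ meet only in $v_k$. Thus $c^n$ and $hc^nh^{-1}$
freely generate a free group in every $\Gamma_k$, and therefore in $K$.
\end{proof}

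\subsection{Cuts and their blobs}

\begin{Def}
A \emph{cut} of a set $X$ is a partition of $X$ into two sides. Two cuts
\emph{cross} if each side of one meets each side of the other. Given a family
of cuts, a \emph{blob} is a maximal subset of $X$ lying on one side of every
cut in the family.
\end{Def}

\begin{Lem}\label{L:tree}
Let $\cA_\tau$, for $\tau\in\R$, be indexed families of cuts of $X$, and
suppose that no two cuts in their union cross. Let $n_\tau(x,y)$ be the number
of members of $\cA_\tau$ separating $x$ from $y$, and suppose that this is an
integrable function of $\tau$ for all $x,y$. Put
$d(x,y)=\int n_\tau(x,y)\,d\tau$. Then there is a distance preserving map from
$(X,d)$ to an $\R$-tree spanned by its image. Any action on $X$ preserving $d$
extends to an isometric action on the tree.
\end{Lem}

\begin{proof}
For four points consider the sums
\[
d(w,x)+d(y,z),\qquad d(w,y)+d(x,z),\qquad d(w,z)+d(x,y).
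\]
A cut which separates one point from the other three contributes equally to
them. The cuts which separate two points from the other two all induce the same
partition, because they do not cross. They contribute nothing to one sum and
equally to the other two. So the two largest sums are equal. This is the four
point condition, which is equivalent to the existence of the tree. The tree is
unique up to unique isometry \cite[Chapter 2]{CHI}, so the action extends.
\end{proof}

We now produce cuts of $K$. Fix $\tau$ outside the countable set $\chi(K)$.
Points of height $\tau$ in any $S_k$ lie in the interiors of edges. Call two
points of height $\tau$ in $S_0$ equivalent if they have the same image in some
$S_k$, and call the equivalence classes \emph{leaves}. A leaf $\Lambda$ defines
a cut of $\Gamma_0$, in which $g$ and $h$ are on opposite sides exactly when
$[gv_0,hv_0]\cap\Lambda$ has odd cardinality. Let $\cA_\tau$ be the family of
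these cuts, and let $\cA_\tau$ be empty for $\tau\in\chi(K)$.

\begin{Lem}\label{L:cuts}
These cuts descend to $K$, no two of them cross, and the pseudometric which
they define is $d_K$. Each coset $gP$ is contained in a blob.
\end{Lem}

\begin{proof}
Let $\xi$ belong to a leaf $\Lambda$ of height $\tau$, and let $\xi_k$ be its
image in $S_k$. Put $\sigma=[gv_0,hv_0]$. The point $\xi_k$ separates $gv_k$
from $hv_k$ exactly when an odd number of points of $\sigma$ map to $\xi_k$.
Since $\sigma$ has only finitely many points of height $\tau$, for large $k$
those mapping to $\xi_k$ are the points of $\sigma\cap\Lambda$. So for all
large $k$, the cut of $\Lambda$ separates $g$ from $h$ if and only if $\xi_k$
separates $gv_k$ from $hv_k$.

It follows that the cut descends to $K$. A crossing of two cuts is witnessed by
four elements, so it would give a crossing in some tree $S_k$, which is
impossible. It also follows that, for large $k$, the number of points of height
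$\tau$ in $[gv_k,hv_k]$ is $n_\tau(g,h)$. For every $k$ this number is at most
the number of points of height $\tau$ in $\sigma$. Dominated convergence gives
$\int n_\tau(g,h)\,d\tau=d_K(g,h)$.

If $d_K(g,h)=0$, the segments $[gv_k,hv_k]$ eventually miss height $\tau$, so
no cut separates $g$ from $h$. It remains to show that $d_K(1,p)=0$ for each
generator $p$ of $P$. For $p\in L$ this is clear. For $p=c$, equation
\eqref{E:s} gives $d_K(1,c)\le4\lambda^k$ for every $k$. Finally, by
\eqref{E:gen},
\[
H_{k+2}^{s_k}=\bigl(H_{k+2}^{s_{k+1}}\bigr)^{s_{k+2}}\le H_{k+4}^{s_{k+2}} .
\]
Thus an element $p$ of $H_{k+2}^{s_k}$ lies in $L^{s_m}$ for arbitrarily large
$m$, and then $d_K(1,p)\le2\lambda^m$.
\end{proof}

\begin{Lem}\label{L:arc}
For each $m\ge0$, only finitely many $g\in K$ satisfy
$d_K(1,g)=d_K(s_m,gs_m)=0$.
\end{Lem}

\begin{proof}
For $k\ge m$ the element $s_m$ is a positive word in $s_k,s_{k+1}$. Height
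therefore identifies the segment $I_k=[v_k,s_mv_k]$ with $[0,\lambda^m]$. We
regard its edges as subintervals and call them the edges \emph{of level $k$}.
Such an edge has the form $e=a[v_k,s_jv_k]$ with $a\in F$ and $j\in\{k,k+1\}$.
The image in $K$ of its stabilizer is the finite group $H(e)=aH_ja^{-1}$. Say
that $g\in K$ \emph{fixes $[x,y]$ at level $k$} if $g\in H(e)$ for every edge
$e\subseteq[x,y]$ of level $k$.

\smallskip
\textbf{Claim.} If $g$ fixes $[x,y]\subseteq[0,\lambda^m]$ at level $k+1$, then
it fixes $[x,y-\lambda^k]$ at level $k$.
\smallskip

Let $e=a[v_k,s_jv_k]$ lie in $[x,y-\lambda^k]$. Both $e$ and the next edge of
level $k$ lie in $[x,y]$, and each begins with an edge of level $k+1$ labelled
$s_{k+1}$. Putting $h=g^a$, we get $h\in H_{k+1}$ and $h^{s_j}\in H_{k+1}$. If
$j=k+1$ we are done. If $j=k$, then by \eqref{E:gen} and (b),
\[
h^{s_k}=r_{k+2}r_{k+1}(h)\in H_{k+2}\cap r_{k+2}(H_{k+2})=H_k^{s_k}.
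\]
So $h\in H_k$, and the claim holds.

Put $\epsilon=\lambda^m/4$ and choose $n\ge m$ with $\lambda^{n-2}\le\epsilon$.
Since $2\lambda^n<\epsilon$, there is an edge
$e\subseteq[\epsilon,2\epsilon]$ of level $n$. We show that every $g$ as in the
statement belongs to $H(e)$.

Choose $k\ge n$ so large that a lift of $g$ moves each endpoint of $I_k$ by
less than $\epsilon$. A point $z\in I_k$ with height in $[\epsilon,3\epsilon]$
then lies in $gI_k$. Since $|\chi(g)|\le d_K(1,g)=0$, the points $z$ and $gz$
of $gI_k$ have the same height, so they are equal. Thus $g$ fixes
$[\epsilon,3\epsilon]$ at level $k$. Apply the claim repeatedly. Since
$\sum_{j\ge n}\lambda^j\le\epsilon$, we find that $g$ fixes
$[\epsilon,2\epsilon]$ at level $n$.
\end{proof}

\subsection{Enlarging a blob}

\begin{Lem}\label{L:Q}
The group $K$ embeds in a finitely presented group $Q$ with Kazhdan's property
\textup{(T)}.
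\end{Lem}

\begin{proof}
By Higman's theorem \cite{HIG}, the finitely generated, recursively presented
group $K$ embeds in a finitely presented group $K_1$. Let $W$ be a
nonelementary hyperbolic group with property (T), such as a cocompact lattice
in $\operatorname{Sp}(2,1)$. By Olshanskii's theorem \cite{OLS}, every
countable group embeds in a quotient of any given nonelementary hyperbolic
group. Embed $K_1$ in a quotient $\overline W$ of $W$, and lift its generators
to $W$. Let $Q$ be obtained from $W$ by imposing the finitely many relations of
$K_1$ on these lifts. Then $Q$ is finitely presented and has property (T), and
the embedding $K_1\to\overline W$ factors through $Q$.
\end{proof}

\begin{Def}
Fix an embedding $\iota:K\to Q$. Identify $P$ with $\iota(P)$, and put
\[
G=Q*_PK .
\]
We keep the names $F$ and $s_k$ for the subgroup and elements of the factor
$K$, and write $t_k=\iota(s_k)\in Q$.
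\end{Def}

\begin{Thm}\label{T:fp}
The group $G$ is finitely presented. It is obtained from $Q*F$ by imposing the
relations
\begin{equation}\label{E:pres}
s_1^{-1}s_0^{-1}s_1s_0=c,\qquad
h^{s_j}=h^{t_j}\quad(h\in H_{j+2},\ j=0,1),
\end{equation}
where $c$ and $h$ are regarded as elements of $Q$.
\end{Thm}

\begin{proof}
Let $\widehat G$ be the group so defined. The relations \eqref{E:pres} hold in
$G$ by the definition of $P$, so there is a natural map $\widehat G\to G$. In
$\widehat G$, the equations \eqref{E:s} hold both for the $s_k$ and for the
$t_k$, with the same elements $c_k$. We show that in $\widehat G$
\begin{equation}\label{E:all}
h^{s_k}=h^{t_k}\quad\text{for all }h\in H_{k+2}\text{ and }k\ge0 .
\end{equation}
This is given for $k=0,1$. Assume it for $k$ and $k+1$. By \eqref{E:gen}, read
in $Q$, the group $H_{k+4}$ is generated by $H_{k+2}^{t_{k+1}}$ and $H_{k+2}$.
It suffices to check that $s_{k+2}$ and $t_{k+2}$ conjugate each of these two
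subgroups in the same way. Let $h\in H_{k+2}$.

For the first subgroup, the inductive hypothesis gives
\[
\bigl(h^{t_{k+1}}\bigr)^{s_{k+2}}=h^{s_{k+1}s_{k+2}}=h^{s_k}=h^{t_k}
=\bigl(h^{t_{k+1}}\bigr)^{t_{k+2}} .
\]
For the second, note that $h^{t_{k+2}}=r_{k+2}(h)$ lies in $H_{k+3}$, where
conjugation by $s_{k+1}$ agrees with conjugation by $t_{k+1}$. Hence
\[
\bigl(h^{t_{k+2}}\bigr)^{s_{k+1}c_k}=h^{t_{k+2}t_{k+1}c_k}=h^{t_k}=h^{s_k}
=\bigl(h^{s_{k+2}}\bigr)^{s_{k+1}c_k},
\]
and so $h^{t_{k+2}}=h^{s_{k+2}}$. This proves \eqref{E:all}.

In particular $h^{s_k}=r_k(h)$ in $\widehat G$ for $h\in H_k$. Thus the natural
maps from $L$ and $F$ define a homomorphism $K\to\widehat G$. By \eqref{E:all}
and the first relation of \eqref{E:pres}, it agrees on the generators of $P$
with the map $K\xrightarrow{\iota}Q\to\widehat G$. We obtain a homomorphism
$G\to\widehat G$ inverse to the natural map.
\end{proof}

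We next extend the cuts from $K$ to $G$. The edges at the vertex $K$ of the
Bass--Serre tree of $Q*_PK$ are indexed by $K/P$. For $g\in G$, let
$\pi(g)\in K/P$ be the first edge of the geodesic from $K$ to $gQ$. The map
$\pi$ is $K$-equivariant and restricts to the natural map on $K$. It is
constant on each coset $gQ$, and on each coset $gK\ne K$.

By Lemma~\ref{L:cuts}, our cuts of $K$ are cuts of $K/P$. For one
representative $a$ of each coset in $G/K$, pull them back by the map
$g\mapsto\pi(a^{-1}g)$. Cuts belonging to the same coset do not cross. Nor do
cuts belonging to distinct cosets $aK$ and $bK$, because all but one of the
branches of the Bass--Serre tree at $aK$ lie in a single branch at $bK$. The
resulting pseudometric on $G$ is
\begin{equation}\label{E:d}
d(g,h)=\sum_{aK\in G/K}d_K\bigl(\pi(a^{-1}g),\pi(a^{-1}h)\bigr).
\end{equation}
Only the vertices $aK$ between $gQ$ and $hQ$ contribute to this sum. The terms
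do not depend on the representatives, so $d$ is left invariant. It restricts to
$d_K$ on $K$, and the blob containing $1$ now contains $Q$.

\begin{Def}
Let $T$ be the $\R$-tree given by Lemma~\ref{L:tree} for these cuts of $G$, and
let $v\in T$ be the image of $1$.
\end{Def}

\begin{Thm}\label{T:action}
The action of $G$ on $T$ is minimal, has no global fixed point, and has finite
arc stabilizers.
\end{Thm}

\begin{proof}
Put $J_m=[v,s_mv]$. Since $d(1,s_m^n)=n\lambda^m$, the element $s_m$ is
hyperbolic and its axis contains $J_m$. The group $G$ is generated by $s_0$,
$s_1$ and $Q$, and $Q$ fixes $v$. So every arc of $T$ is covered by finitely
many translates of $J_0$ and $J_1$. In particular $T$ is a union of axes, and
the action is minimal without a fixed point.

Comparing lengths shows that $J_m=J_{m+1}\cup s_{m+1}J_{m+2}$. It follows that
every arc contains a translate of some $J_m$. Suppose that $g$ fixes $J_m$. By
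\eqref{E:d},
\[
d_K(\pi(g),P)=d_K(\pi(gs_m),s_mP)=0 .
\]
Since $d_K(1,s_m)>0$, we have $\pi(g)\ne\pi(gs_m)$, and therefore $g\in K$. By
Lemma~\ref{L:arc} there are only finitely many such $g$.
\end{proof}

The instability is visible here. Every arc contains a translate of $J_m$ for
all large $m$, and $J_m$ is fixed by $H_m$.

\subsection{Subgroups of codimension one}

\begin{Lem}\label{L:hyp}
A nontrivial element $\gamma\in F$ is either hyperbolic on $T$ or conjugate in
$F$ to a power of $c$.
\end{Lem}

\begin{proof}
Let $w_k$ be the cyclically reduced cyclic word for $\gamma$ in the basis
$s_k,s_{k+1}$, and give $s_j^{\pm1}$ length $\lambda^j$. The length of $w_k$ is
the translation length of $\gamma$ on $S_k$. In any $\R$-tree the translation
length equals $\max\{0,d(x,\gamma^2x)-d(x,\gamma x)\}$ for every point $x$. So
the lengths of the $w_k$ converge to the translation length of $\gamma$ on $T$.
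Suppose that this is zero. Then $\chi(\gamma)=0$, so each $w_k$ has letters of
both signs.

Divide $w_k$ into \emph{runs}, the maximal subwords of constant sign. They are
paired off into subwords $x^{-1}y$, where $x$ and $y$ are positive words with
different first letters. After the substitution $s_k=s_{k+1}s_{k+2}$, both $x$
and $y$ begin with $s_{k+1}$. Cancel these two letters in every pair.

If a run disappears, then $w_{k+1}$ has fewer runs than $w_k$. If none
disappears, the result is already cyclically reduced. Indeed, one of the new
words $x,y$ begins with $s_{k+2}$ and the other with $s_{k+1}$, and positive
words which had different last letters still do. In this case every run has
lost exactly $\lambda^{k+1}$ in length.

Choose $k$ beyond which the number of runs is constant. Since the total length
tends to zero, every run of $w_k$ has length
$\sum_{j>k}\lambda^j=\lambda^k+\lambda^{k+1}$. As $\lambda$ is irrational,
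every run has exactly one letter of each kind. A cyclically reduced word with
this property is, up to rotation, a power of $c_k$.
\end{proof}

\begin{Lem}\label{L:axis}
Suppose that $E\le G$ contains an element $\gamma$ which is hyperbolic on $T$,
and contains finite nonabelian simple groups of arbitrarily large order. Then
$E$ is not small.
\end{Lem}

\begin{proof}
Let $\ell$ be the axis of $\gamma$, and let $N$ be its pointwise stabilizer,
which is finite. The isometry group of a line is solvable, so a nonabelian
simple group preserving $\ell$ lies in $N$. Hence some $h\in E$ has
$h\ell\ne\ell$.

Let $\rho$ be a ray in $\ell$. The pointwise stabilizers of the rays
$\gamma^n\rho$ are finite, conjugate and nested. They are therefore all equal,
and so equal to $N$. If $\ell\cap h\ell$ contained a ray, one of
$h\gamma^{\pm1}h^{-1}$ would agree with $\gamma$ on a subray. It would then
belong to $\gamma N$ and have axis $\ell$, contrary to $h\ell\ne\ell$. So
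$\ell\cap h\ell$ is bounded, and ping-pong applies.
\end{proof}

\begin{Thm}\label{T:codim}
No subgroup of codimension one in $G$ is small.
\end{Thm}

\begin{proof}
Let $\bar A\subseteq E\backslash G$ witness that $E$ has codimension one. The
map $q\mapsto1_{\bar Aq}-1_{\bar A}$ is a cocycle on $Q$ with values in real
$\ell^2(E\backslash G)$. Every such cocycle on a group with property (T) is a
coboundary \cite[Theorem 2.12.4]{BHV}. So $1_{\bar A}+f$ is $Q$-invariant for
some $f\in\ell^2(E\backslash G)$. The set where this function exceeds $1/2$
differs from $\bar A$ by a finite set. We may thus assume that
$\bar AQ=\bar A$.

Let $X\subseteq G$ be the preimage of $\bar A$, so that $X=EXQ$. Since
$G=\langle Q,F\rangle$, some coset $gF$ meets both $X$ and its complement.
Translating $X$ on the left and conjugating $E$, we may assume that this coset
is $F$.

Put $D_j=\bar A\triangle\bar As_j^{-1}$. Thus $Eg\in D_j$ exactly when $X$
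separates $g$ from $gs_j$. The word length of $s_j$ in $s_0,s_1$ is at most
$2^j$, so $|D_j|\le C2^j$ for some constant $C$. Both $H_{j+2}$ and
$H_{j+2}^{s_j}$ lie in $P\le Q$, so $H_{j+2}$ permutes $D_j$. For large $j$ we
have $|H_{j+2}|>|D_j|!$, and the simple group $H_{j+2}$ must act trivially.
Hence there is $k$ such that
\begin{equation}\label{E:big}
gH_{j+2}g^{-1}\le E\quad\text{whenever $j\ge k$ and $X$ separates $g$ from
$gs_j$.}
\end{equation}
For every $j$, the elements $s_j,s_{j+1}$ generate $F$, so one of $D_j,D_{j+1}$
is nonempty. By \eqref{E:big}, $E$ contains finite nonabelian simple groups of
arbitrarily large order.

Write $a=s_k$ and $b=s_{k+1}$, and consider the Cayley tree of $F$ for this
basis. Mark the edge $\{gb^{-1},g\}$ if $X$ separates $g$ from $ga$, and mark
the edge $\{ga^{-1},g\}$ if $X$ separates $g$ from $gb$. At least one edge is
marked. The four edges at a vertex $g$ correspond to the pairs
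\[
(g,ga),\qquad(ga,gab),\qquad(gb,gba),\qquad(g,gb).
\]
Now $gba=gabc_k$ and $c_k\in Q$, so $X$ does not separate $gab$ from $gba$.
Thus every vertex meets an even number of marked edges. It follows that a
component $Y$ of the union of the marked edges is an infinite tree.

The group $E\cap F$ permutes the marked edges, and it has finitely many orbits
because $D_k$ and $D_{k+1}$ are finite. So some $\gamma\ne1$ in $E\cap F$ takes
one edge of $Y$ to another. Then $\gamma Y=Y$, and the axis of $\gamma$ in the
Cayley tree is contained in $Y$. Lemma~\ref{L:hyp} leaves two cases.

\smallskip
\noindent\textsc{Case I:} $\gamma$ is hyperbolic on $T$.

Then $E$ is not small, by Lemma~\ref{L:axis}.

\smallskip
\noindent\textsc{Case II:} $\gamma=gc^ng^{-1}$ with $g\in F$ and $n\ne0$.

Since $c_k=b^{-1}a^{-1}ba$ is cyclically reduced, the axis of $\gamma$ contains
the edge $\{gb^{-1},g\}$. This edge is therefore marked, so $X$ separates $g$
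from $gs_k$. By \eqref{E:big}, the group $E$ contains
$g\langle c^n,H_{k+2}\rangle g^{-1}$, which is not small by Lemma~\ref{L:free}.
\end{proof}

It remains to assemble the pieces.

\begin{Main}
There is a finitely presented group $G$ with an isometric action on an
$\R$-tree $T$ such that:
\begin{enumerate}[(I)]
\item the action is minimal and has no global fixed point;
\item every arc stabilizer is finite;
\item every subgroup of codimension one in $G$ contains a free group of rank
two.
\end{enumerate}
In particular, no finite index subgroup of $G$ splits over a small subgroup.
\end{Main}

\begin{proof}
The group $G=Q*_PK$ is finitely presented by Theorem~\ref{T:fp}.
Theorem~\ref{T:action} gives (I) and (II), and Theorem~\ref{T:codim} gives
(III). The edge group of a splitting of a finite index subgroup has codimension
one in $G$, so the last statement follows from (III).
\end{proof}

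\begin{thebibliography}{99}

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property
(T)}, Cambridge University Press, 2008.

\bibitem{BF} M.~Bestvina and M.~Feighn, \emph{Stable actions of groups on real
trees}, Invent. Math. 121 (1995), 287--321.

\bibitem{BH} M.~Bestvina and M.~Handel, \emph{Train tracks and automorphisms of
free groups}, Ann. of Math. 135 (1992), 1--51.

\bibitem{BOW} B.~H.~Bowditch, \emph{Treelike structures arising from continua
and convergence groups}, Mem. Amer. Math. Soc. 139 (1999), no.~662.

\bibitem{CHI} I.~Chiswell, \emph{Introduction to $\Lambda$-trees}, World
Scientific, 2001.

\bibitem{D1} M.~J.~Dunwoody, \emph{The accessibility of finitely presented
groups}, Invent. Math. 81 (1985), 449--457.

\bibitem{D2} M.~J.~Dunwoody, \emph{A small unstable action on a tree}, Math.
Res. Lett. 6 (1999), 697--710.

\bibitem{FIO} E.~Fioravanti, \emph{$\R$-trees and accessibility over
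arc-stabilisers}, arXiv:2603.11116.

\bibitem{GLP} D.~Gaboriau, G.~Levitt and F.~Paulin, \emph{Pseudogroups of
isometries of $\R$ and Rips' theorem on free actions on $\R$-trees}, Israel J.
Math. 87 (1994), 403--428.

\bibitem{GUI} V.~Guirardel, \emph{Actions of finitely generated groups on
$\R$-trees}, Ann. Inst. Fourier 58 (2008), 159--211.

\bibitem{HIG} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc.
Roy. Soc. London Ser. A 262 (1961), 455--475.

\bibitem{LP} G.~Levitt and F.~Paulin, \emph{Geometric group actions on trees},
Amer. J. Math. 119 (1997), 83--102.

\bibitem{MIN} A.~Minasyan, \emph{New examples of groups acting on real trees},
J. Topol. 9 (2016), 192--214.

\bibitem{MS} J.~W.~Morgan and P.~B.~Shalen, \emph{Degenerations of hyperbolic
structures, III}, Ann. of Math. 127 (1988), 457--519.

\bibitem{OLS} A.~Yu.~Olshanskii, \emph{SQ-universality of hyperbolic groups},
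Sb. Math. 186 (1995), 1199--1211.

\bibitem{SCO} P.~Scott, \emph{Ends of pairs of groups}, J. Pure Appl. Algebra
11 (1977), 179--198.

\bibitem{SEL} Z.~Sela, \emph{Acylindrical accessibility for groups}, Invent.
Math. 129 (1997), 527--565.

\bibitem{SH1} P.~B.~Shalen, \emph{Dendrology of groups: an introduction}, in
Essays in group theory, MSRI Publ. 8, Springer, 1987, 265--319.

\bibitem{SH2} P.~B.~Shalen, \emph{Dendrology and its applications}, in Group
theory from a geometrical viewpoint, World Scientific, 1991, 543--616.

\bibitem{SWE} E.~Swenson, \emph{From cuts to $\R$ trees}, arXiv:2007.02158.

\end{thebibliography}

\end{document}
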